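\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\cg}{\operatorname{cov.gon}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The irrationality of the moduli space of Riemann surfaces]
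{Quadratic differentials along covering curves and the irrationality
of the moduli space of Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Every algebraic curve through a very general point of the moduli space
$\M_g$ has gonality at least $c\sqrt g$, where $c>0$ is an absolute
constant. Hence the covering gonality and the degree of irrationality
of $\M_g$ tend to infinity with the genus. The best lower bound known
before was $2$. We show that a covering curve of small gonality carries
many families of quadratic differentials of small height, and we rule
this out by a Castelnuovo-Severi inequality for fibred surfaces.
\end{abstract}

\maketitle

\section*{Introduction}

A cotangent vector to the moduli space $\M_g$ of compact Riemann
surfaces of genus $g$ is a holomorphic quadratic differential. The
$L^2$ product of such differentials gives the Weil-Petersson metric,
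whose K\"ahler class is a multiple of the tautological class $\kappa_1$
by a theorem of Wolpert \cite{Wol}. Kontsevich \cite{Kon} and Mirzakhani
\cite{Mir} computed tautological intersection numbers as symplectic
volumes, and Mondello \cite{Mon} connected their two approaches by
degenerating the Weil-Petersson Poisson tensor to Kontsevich's.

These results measure the size of $\M_g$ very precisely. Much less is
known about an older question: how hard is it to write down the general
Riemann surface of genus $g$ by algebraic equations? Severi expected
that one could do it with coefficients that are rational functions of
free parameters. Harris, Mumford and Eisenbud \cite{HM}, \cite{EH}
disproved this by showing that $\M_g$ is of general type for $g\geq 24$.
In particular, no rational curve passes through its general point.

There are two standard ways to make the question quantitative (see
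\cite{BDELU}). The \emph{degree of irrationality} $\irr(W)$ of an
$n$-dimensional variety $W$ is the least degree of a dominant rational
map $W\dashrightarrow\PP^n$. For a curve, this number is called the
\emph{gonality}. The \emph{covering gonality} $\cg(W)$ is the least $k$
such that a curve of gonality $k$ passes through the general point of
$W$. Pulling back lines shows that $\cg(W)\leq\irr(W)$.

Donagi proposed to bound these invariants for $\M_g$
\cite[Problem 4.4]{BDELU}. Agostini, Barros and Lai \cite[\S1]{ABL}
observed that the only known lower bound for either of them is the
bound $2$ coming from \cite{HM}, and asked whether they tend to infinity
with $g$. Very recently, Farkas \cite{Far} proved that a curve through a
general point of $\M_g$ has \emph{genus} at least $(1-o(1))g$. This still
leaves open the possibility that $\M_g$ is covered by hyperelliptic
curves.

The usual lower bound for the covering gonality \cite[\S1]{BDELU}
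requires canonical forms that separate many points, whereas \cite{HM}
only provides pluricanonical ones. The difference is essential. A double
cover of $\PP^n$ with a smooth branch divisor of high degree is of
general type and has large volume, but its degree of irrationality is
$2$.

In this paper we answer the question of \cite{ABL}, with a polynomial
lower bound.

\begin{theorem*}
There is an absolute constant $c>0$ such that
\[
\irr(\M_g)\ \geq\ \cg(\M_g)\ \geq\ c\sqrt g
\qquad\text{for all } g\geq 2 .
\]
\end{theorem*}

It follows that every variety dominating $\M_g$, of any dimension, has
degree of irrationality at least $c\sqrt g$
(Corollary~\ref{cor:main}). Thus, however many free parameters
$t_1,\dots,t_n$ one allows, the coefficients in the equations of the
general Riemann surface of genus $g$ generate an extension of
$\C(t_1,\dots,t_n)$ of degree at least $c\sqrt g$.

Like \cite{Mon}, we start from the cotangent bundle of moduli space,
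but our methods are algebraic and we do not use the formulae proved
there. The property we exploit is that \emph{cotangent vectors to
$\M_g$ at $X$ also define a map from $X$ to a projective space}.

Let $C$ be a general member of a covering family of curves, of genus
$b$ and gonality $k$. The differentials of the parameters of the family
are $3g-4$ cotangent vectors along $C$. Seen as quadratic differentials,
they have poles at some points of $C$, but $O(b)$ linear conditions are
enough to remove all of these poles. We solve the conditions with
coefficients that are polynomials in a function of degree $k$ on $C$.
This gives $2g$ independent regular families of quadratic differentials,
with values in a line bundle of degree only $O(kb/g)$. They map the
surface fibred over $C$ to $\PP^{2g-1}$, and the hyperplane class has
self-intersection $O(kb)$. Then we apply the following inequality (see
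Theorem~\ref{thm:CS}), which holds for arbitrary fibrations.

\begin{theorem*}
Let $\Sigma$ be a smooth projective surface fibred over a curve of genus
$b$ and gonality $k$, and let $\Phi:\Sigma\to\PP^N$ be a morphism, with
$N\geq3$ and hyperplane class $H$. If all but finitely many fibres are
mapped birationally onto pairwise distinct nondegenerate curves, then
\[
b\ \leq\ \frac{k+1}{N-1}\,H^2 .
\]
\end{theorem*}

In our case this reads $b=O(k^2b/g)$. The genus $b$, over which we have
no control, cancels, and the main theorem follows.

Several ingredients are borrowed. The construction of the differentials
is Siegel's lemma over $\C(t)$, and the proof of the inequality above
adapts Castelnuovo's bound for the genus of a space curve. The orbifold
points of moduli space are handled through the ages of automorphisms,
as in \cite{HM}. Bounds of order $b$ for the degree of $C$ and for its
number of bad fibres also appear in \cite[Theorem 3.7]{Far}, where the
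bad fibres are sorted by age in the same way as in
Proposition~\ref{prop:colength}. We need in addition to count nontrivial
eigenvalues, so we give complete proofs.

\subsection*{Plan of the paper}
Section~\ref{sec:moduli} states the known results that we use and
bounds the Weil-Petersson area of a covering curve by its genus.
In Section~\ref{sec:ages}, we estimate the eigenvalues of an
automorphism of a stable curve on quadratic differentials.

In Section~\ref{sec:diff}, we compare quadratic differentials with
cotangent vectors along a covering curve and we construct the
differentials of small height. Section~\ref{sec:CS} contains the
inequality for fibred surfaces, and Section~\ref{sec:main} the proof of
the main theorem and of its consequences.

Appendix~\ref{app} proves two elementary facts about points in
projective space.

\section{The moduli space of stable curves}\label{sec:moduli}

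We work over $\C$. Unless otherwise stated, we assume $g\geq 56$.

\subsection{Deformations and quadratic differentials}\label{ss:def}
Let $\Mbar_g$ be the coarse moduli space of stable curves, and let
$U\subset\M_g$ be the open set of smooth curves without nontrivial
automorphisms. It is smooth and carries a universal family.

We recall the local structure of $\Mbar_g$ from
\cite[Chapters XI--XIII]{ACG}. A stable curve $X$ has a Kuranishi family
$\pi:\mathcal X\to V$, where $V$ is a bounded neighbourhood of $0$ in
$\C^{3g-3}$. The group $\aut(X)$ acts on this family, $V/\aut(X)$ is a
neighbourhood of $[X]$ in $\Mbar_g$, and $V\to V/\aut(X)$ is an
unramified Galois cover over $U$. The singular fibres lie over a normal
crossing divisor $\Delta\subset V$. The dual of the Kodaira-Spencer map
is an equivariant isomorphism
\begin{equation}\label{eq:KS}
\pi_*\omega_\pi^{2}\ \cong\ \Omega^1_V(\log\Delta).
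\end{equation}

\subsection{Divisor classes}
Let $\lambda$ be the Hodge class, let $\delta_i$ be the boundary classes
of the moduli stack, and put $\delta=\sum_i\delta_i$ and
$\kappa=\kappa_1$. We regard them as elements of
$\operatorname{Pic}(\Mbar_g)\otimes\Q$. Mumford's formulae are
\begin{equation}\label{eq:mumford}
12\lambda=\kappa+\delta,\qquad c_1(\pi_*\omega_\pi^2)=\lambda+\kappa .
\end{equation}
The class $\kappa$ is ample. If $\pi:S\to C'$ is a family of stable
curves over a complete curve, with smooth general fibre, then
$\omega_\pi$ is nef and its self-intersection is the degree of $\kappa$
on $C'$. For these facts, see \cite[Chapters XIII--XIV]{ACG}.

We also need the two results behind the theorem that $\M_g$ is of
general type.

\begin{theorem}[\cite{HM}]\label{thm:HM}
The canonical class of $\Mbar_g$ is $K=13\lambda-2\delta-\delta_1$. Every
pluricanonical form on the smooth locus of $\Mbar_g$ extends
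holomorphically to any desingularization of $\Mbar_g$.
\end{theorem}

\begin{theorem}[\cite{HM}, \cite{EH}]\label{thm:EH}
There is an effective $\Q$-divisor $\Dd$ on $\Mbar_g$ of class
\[
a\lambda-\delta_0-\sum_{i\geq1}c_i\delta_i,
\qquad\text{with } a\leq\frac{25}{4}\text{ and } c_i\geq\frac32 .
\]
\end{theorem}

For odd $g$ one takes a multiple of the Brill-Noether divisor, which has
$a=6+\frac{12}{g+1}$ and $c_i=\frac{6i(g-i)}{g+1}$. For $g=2h$ one takes
a multiple of the Petri divisor of \cite[Theorem 2]{EH}, which has
$a=6+\frac{7h+1}{h(h+1)}$ and $c_i\geq c_1=\frac{(2h-1)(3h+1)}{h(h+1)}$.

\subsection{Covering families}\label{ss:cover}
Let $k=\cg(\M_g)$. As explained in \cite[\S1]{BDELU}, there are a smooth
variety $B$ of dimension $3g-4$, a smooth family of connected projective
curves $Z\to B$, and a dominant morphism
\[
f:Z\longrightarrow\Mbar_g
\]
such that the general fibre of $Z\to B$ has gonality $k$ and is mapped by
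$f$ birationally onto its image. Put $D=Z\setminus f^{-1}(U)$. After
shrinking $B$, we can assume that $D$ is a divisor, possibly empty,
which is \'etale over $B$.

From now on, $C$ is a general fibre of $Z\to B$. We call $b$ its genus
and we fix a map $\varpi:C\to\PP^1$ of degree $k$. Since $C$ is general,
$f$ is \'etale at all but finitely many points of $C$. For $P\in C$, we
denote by $X_P$ the stable curve corresponding to $f(P)$. We write
$\kappa\cdot C$ for the degree of $f^*\kappa$ on $C$, and similarly for
the other classes.

\subsection{The Weil-Petersson area of a covering curve}
Up to a constant factor, $\kappa\cdot C$ is the Weil-Petersson area of
$f(C)$. It is bounded by the genus of $C$, uniformly in $g$.

\begin{lemma}\label{lemma:area}
We have $0<\kappa\cdot C\leq 48(b-1)$ and $0\leq\delta\cdot C\leq 53(b-1)$.
In particular, $b\geq2$.
\end{lemma}

\begin{proof}
The lower bounds hold because $\kappa$ is ample and $f(C)$ meets $\M_g$.
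By Theorems~\ref{thm:HM} and~\ref{thm:EH},
\[
K=2\Dd+\frac{13-2a}{12}(\kappa+\delta)+(2c_1-3)\delta_1
+\sum_{i\geq2}(2c_i-2)\delta_i .
\]
As $13-2a\geq1/2$, the class $K-\kappa/24$ is $\Q$-effective. So, for a
suitable $n>0$, we can write $nK\sim A+F$, where $A$ is very ample of
class $n\kappa/24$ and $F$ is effective.

Multiplying the sections of $A$ by an equation of $F$, we obtain
$n$-canonical forms. They extend to a desingularization of $\Mbar_g$,
and so they pull back to holomorphic forms on $Z$. Because
$K_Z|_C\cong K_C$, they restrict to sections of $K_C^n$. For general
$C$, these sections define the composition of $f|_C$ with the embedding
given by $A$. Hence $A\cdot C\leq n(2b-2)$, that is
$\kappa\cdot C\leq48(b-1)$.

Moreover $\Dd\cdot C\geq0$, which gives
$\delta\cdot C\leq\frac{25}{48}(\kappa+\delta)\cdot C$. Therefore
$\delta\cdot C\leq\frac{25}{23}\,\kappa\cdot C\leq53(b-1)$.
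\end{proof}

\section{Automorphisms and ages}\label{sec:ages}

\begin{definition}
Suppose that a linear map of finite order has eigenvalues
$e^{2\pi i\theta_j}$, listed with multiplicity, where $0\leq\theta_j<1$.
Its \emph{age} is $\sum_j\theta_j$, and $\nu$ denotes the number of $j$
with $\theta_j\neq0$. If $\sigma$ is an automorphism of a stable curve
$X$, then $\age(\sigma)$ and $\nu(\sigma)$ refer to the action of
$\sigma^*$ on $H^0(X,\omega_X^2)$.
\end{definition}

\begin{proposition}\label{prop:age}
There is an absolute constant $e_0$ such that every automorphism
$\sigma$ of a stable curve $X$ of genus $g$ satisfies:
\begin{itemize}
\item[(a)] $\nu(\sigma)\leq19\age(\sigma)$;
\item[(b)] if $\age(\sigma)<2$, then $\sigma$ has order at most $e_0$;
\item[(c)] if $\age(\sigma)<2$ and $X$ is smooth, then $\sigma$ is the
identity.
\end{itemize}
\end{proposition}

We first treat a smooth curve with marked points.

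\begin{lemma}\label{lemma:smooth}
Let $Y$ be a compact Riemann surface of genus $h$ and let $D_Y\subset Y$
be a set of $n$ points, with $2h-2+n>0$. Let $\tau\neq\mathrm{id}$ be an
automorphism of $Y$ preserving $D_Y$, and let it act on
$H^0(Y,\omega_Y^2(D_Y))$, which has dimension $u=3h-3+n$. Then
$\nu\leq19\age$. If $u\geq6$, then also $u\leq19\age$.
\end{lemma}

\begin{proof}
We have $H^1(Y,\omega_Y^2(D_Y))=0$. By the holomorphic Lefschetz formula,
$\tr(\tau^*)$ is a sum over the fixed points of $\tau$. A fixed point
with multiplier $\zeta$ contributes $\zeta/(1-\zeta)$ if it lies in
$D_Y$, and $\zeta^2/(1-\zeta)$ otherwise. The real parts of these numbers
are $-\frac12$ and $-\frac12-\operatorname{Re}\zeta\leq\frac12$. There
are at most $2h+2$ fixed points, so
\[
\operatorname{Re}\tr(\tau^*)\leq h+1\leq\frac u3+2 .
\]
If $u\geq6$, it follows that
\[
2\pi\age\ \geq\ \sum_j(1-\cos2\pi\theta_j)\ \geq\ \frac{2u}3-2\ \geq\ \frac u3 ,
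\]
and so $\nu\leq u\leq6\pi\age\leq19\age$.

If $u\leq5$, then $h\leq2$ and we claim that $\tau$ has order at most
$10$. For $h=0$, the map $\tau$ is a rotation and $3\leq n\leq8$, so
$D_Y$ contains a free orbit. For $h=1$, either $\tau$ has a fixed point
and order at most $6$, or it acts freely on $D_Y$, and $1\leq n\leq5$.
For $h=2$, Wiman's bound $4h+2$ applies. Thus every nonzero $\theta_j$
is at least $1/10$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:age}]
Let $Y$ run over the components of the normalization of $X$, and let
$D_Y\subset Y$ be the preimage of the nodes. Taking quadratic residues
gives an equivariant exact sequence
\[
0\to\bigoplus_Y H^0(Y,\omega_Y^2(D_Y))\to H^0(X,\omega_X^2)\to
\bigoplus_{\text{nodes}}\C\to0 ,
\]
where $\sigma$ acts on the last term by permuting the coordinates. Both
$\nu$ and the age are additive, so we can examine each orbit of
components or of nodes separately.

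Consider an orbit of $r\geq2$ summands, each of dimension $u$. The
eigenvalues of $\sigma$ on their sum are all the $r$-th roots of the
eigenvalues of $\sigma^r$ on one summand. The $r$-th roots of
$e^{2\pi i\theta}$ contribute $\theta+(r-1)/2$ to the age. So this orbit
has age at least $u(r-1)/2\geq ur/4$, which is a quarter of its
dimension. A fixed node, or a component on which $\sigma$ is the
identity, contributes nothing. Any other fixed component is covered by
Lemma~\ref{lemma:smooth}. This proves (a).

Suppose now that $\age(\sigma)<2$. By the estimates above, $\sigma$
preserves every component with $u\geq38$ and is the identity on it. This
proves (c), since $3g-3\geq38$. Moreover, every orbit of nodes has length
at most $4$, so $\sigma^{24}$ fixes both branches at every node and
preserves every component. The pointed components with $u\leq37$ belong
to finitely many types $(h,n)$, so their automorphism groups have
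bounded order. This proves (b).
\end{proof}

\section{Quadratic differentials along a covering curve}\label{sec:diff}

Over $C\setminus D$, the spaces $H^0(X_P,\omega^2)$ form a vector bundle,
which the codifferential of $f$ maps to $\Omega^1_Z|_C$. In this section
we extend this map to all of $C$ and bound the length of its cokernel.

\subsection{Local lifts}
Let $P\in C$. Choose coordinates $(z,y)$ on a small polydisc of $Z$
centred at $P$, where $y=(y_1,\dots,y_{3g-4})$ are coordinates on $B$.
We can assume that $D$ meets the polydisc in $\{z=0\}$ if $P\in D$, and
that it misses the polydisc otherwise. We can also assume that $f$ maps
the polydisc into a relatively compact subset of the chart
$V/\aut(X_P)$ of Section~\ref{ss:def}.

The set $\{z\neq0\}$ is mapped to $U$. So the cover $V\to V/\aut(X_P)$
has a monodromy $\sigma_P\in\aut(X_P)$ around $\{z=0\}$. Let $e=e_P$ be
its order and put $\zeta=e^{2\pi i/e_P}$. After the substitution $z=w^e$,
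the map $f$ lifts to a map $\tilde f$ with values in $V$, such that
\[
\tilde f(\zeta w,y)=\sigma_P\,\tilde f(w,y).
\]
Being bounded, $\tilde f$ extends holomorphically across $\{w=0\}$.

\begin{definition}
The point $P\in C$ is \emph{bad} if $X_P$ is singular or
$\sigma_P\neq\mathrm{id}$. We denote by $s$ the number of bad points.
\end{definition}

All bad points lie in $D$. The contribution of $P$ to $\delta\cdot C$ is
$1/e_P$ times the order at $w=0$ of the pull-back of an equation of
$\Delta$ to $\{y=0\}$. Hence
\begin{equation}\label{eq:delta}
\delta\cdot C\ \geq\sum_{X_P\text{ singular}}\frac1{e_P}.
\end{equation}

We also fix a connected finite cover $\rho:C'\to C$ whose ramification
index at every point over $P$ is divisible by $e_P$, for all $P$. Call
$r$ its degree. By the local description above, the family of smooth
curves over $\rho^{-1}(C\setminus D)$ extends to a family of stable
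curves $\pi:S\to C'$.

\subsection{Quadratic differentials and cotangent vectors}
Let $\Ee$ be the vector bundle on $C$ that equals
$\Omega^1_Z(\log D)|_C$ near the bad points and $\Omega^1_Z|_C$
elsewhere. It contains $\Omega_Z^1|_C$ as a subsheaf, and
\[
\deg\Ee=2b-2+s .
\]

Let $Q_P$ be the restriction of $\tilde f^*\pi_*\omega_\pi^2$ to the
$w$-disc $\{y=0\}$, and let $E_P$ be the pull-back of $\Ee$ to the same
disc. By \eqref{eq:KS}, the codifferential of $\tilde f$ gives a map
\[
\iota_P:Q_P\longrightarrow E_P .
\]
This map is holomorphic. Indeed, at a bad point we have
$\tilde f^{-1}(\Delta)\subset\{w=0\}$, so logarithmic forms pull back to
combinations of $dw/w=\frac1e\,dz/z$ and the $dy_i$. At the other points
$\Delta$ can be taken to be empty. Moreover, $\iota_P$ is generically an
isomorphism and commutes with the action of $w\mapsto\zeta w$.

Put $j_P=\frac1{e_P}\ord_w(\det\iota_P)$ and $J=\sum_{P\in C}j_P$. The maps
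$\iota_P$ pull back to a single map $\pi_*\omega_\pi^2\to\rho^*\Ee$ on
$C'$. Comparing degrees and using \eqref{eq:mumford}, we obtain
\begin{equation}\label{eq:J}
J=2b-2+s-(\lambda+\kappa)\cdot C\ \leq\ 2b+s .
\end{equation}

\begin{definition}
We denote by $\Qq$ the vector bundle on $C$ whose sections near $P$ are
the sections of $Q_P$ invariant under $w\mapsto\zeta w$. The maps
$\iota_P$ embed $\Qq$ as a subsheaf of $\Ee$, and we call $\ell$ the
length of $\Ee/\Qq$.
\end{definition}

By construction, a section of $\Qq$ pulls back to a \emph{holomorphic}
section of $\pi_*\omega_\pi^2$ on $C'$. Although $\Ee$ has rank $3g-3$,
the length $\ell$ satisfies a bound that does not involve $g$.

\begin{proposition}\label{prop:colength}
We have $\ell\leq76\,b+38\,e_0\,(\delta\cdot C)$. In particular,
$\ell\leq c_0\,b$ for an absolute constant $c_0$.
\end{proposition}

\begin{proof}
Fix $P$ and write $e=e_P$. By averaging, we can choose a frame $(q_i)$
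of $Q_P$ such that pull-back by $w\mapsto\zeta w$ multiplies $q_i$ by
$\zeta^{a_i}$, with $0\leq a_i<e$. The $\zeta^{a_i}$ are the eigenvalues
of $\sigma_P^*$ on $H^0(X_P,\omega^2)$.

The bundle $E_P$ has an invariant frame. In this frame, the coefficients
of $\iota_P(q_i)$ are holomorphic functions that get multiplied by
$\zeta^{a_i}$, and so they are divisible by $w^{a_i}$. Therefore
\begin{equation}\label{eq:jage}
j_P\ \geq\ \frac1e\sum_i a_i=\age(\sigma_P).
\end{equation}
A frame of $\Qq$ at $P$ consists of the $q_i$ with $a_i=0$ and of the
$w^{e-a_i}q_i$ with $a_i\neq0$. So the length of $\Ee/\Qq$ at $P$ is
\[
j_P+\sum_{a_i\neq0}\frac{e-a_i}{e}
=j_P+\nu(\sigma_P)-\age(\sigma_P)\ \leq\ 19\,j_P ,
\]
by Proposition~\ref{prop:age}(a) and \eqref{eq:jage}. Thus
$\ell\leq19J$.

It remains to count the bad points. By \eqref{eq:jage}, at most $J/2$ of
them have $\age(\sigma_P)\geq2$. At each of the others, $X_P$ is singular
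and $e_P\leq e_0$, by Proposition~\ref{prop:age}(b) and (c). Using
\eqref{eq:delta}, we get
\[
s\leq \frac J2+e_0\,(\delta\cdot C).
\]
Together with \eqref{eq:J}, this gives $J\leq4b+2e_0(\delta\cdot C)$. The
last assertion follows from Lemma~\ref{lemma:area}.
\end{proof}

\subsection{Differentials of small height}
So far, the gonality of $C$ has played no role. It enters in the
following form of Siegel's lemma.

\begin{proposition}\label{prop:siegel}
There are a line bundle $M$ on $C$ with
\[
0\leq\deg M\leq\frac{k\,\ell}{g-3}
\]
and sections $q_1,\dots,q_{2g}$ of $\Qq\otimes M$ that are linearly
independent at the general point of $C$.
\end{proposition}

\begin{proof}
As $C$ is a fibre of $Z\to B$, its conormal bundle $T$ is trivial. Thus
\[
T\cong\Oo_C^{\,3g-4}\subset\Omega^1_Z|_C\subset\Ee .
\]
Put $T_0=T\cap\Qq$. Then $T/T_0$ injects into $\Ee/\Qq$, so its length is
at most $\ell$. Let $\mathcal A$ be the kernel of the composition
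\[
\Oo_{\PP^1}^{\,3g-4}\longrightarrow\varpi_*T\longrightarrow\varpi_*(T/T_0).
\]
It has colength at most $\ell$ in a trivial bundle. Hence
$\mathcal A\cong\bigoplus_i\Oo_{\PP^1}(-m_i)$, with
\[
0\leq m_1\leq\dots\leq m_{3g-4},\qquad \sum_i m_i\leq\ell .
\]
Put $m=m_{2g}$. The $g-3$ integers $m_{2g},\dots,m_{3g-4}$ are all at
least $m$, so $m\leq\ell/(g-3)$.

Using the first $2g$ summands, we can find an injective map
$\Oo_{\PP^1}(-m)^{2g}\to\mathcal A$. The map $\varpi^*\mathcal A\to T$ is
injective, and it takes values in $T_0$ by the definition of
$\mathcal A$. So we obtain an injective map
$\varpi^*\Oo_{\PP^1}(-m)^{2g}\to\Qq$, and we can take
$M=\varpi^*\Oo_{\PP^1}(m)$.
\end{proof}

\section{A Castelnuovo-Severi inequality for fibred surfaces}\label{sec:CS}

If a curve of genus $b$ is mapped birationally onto its image in
$\PP^1\times\PP^1$ by two functions of degrees $k$ and $k'$, then
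$b\leq(k-1)(k'-1)$. We need a version of this classical inequality in
which the second function is replaced by a family of curves in
projective space. In this section, $C$ is any smooth connected
projective curve.

\begin{theorem}\label{thm:CS}
Let $C$ have genus $b$ and let $\varpi:C\to\PP^1$ have degree $k$. Let
$\Sigma$ be a smooth projective surface with a fibration $\Sigma\to C$,
let $\Phi:\Sigma\to\PP^N$ be a morphism with $N\geq3$, and put
$H=\Phi^*\Oo(1)$. Suppose that, for $P$ in a dense Zariski open subset
$C^\circ\subset C$,
\begin{itemize}
\item[-] the fibre $\Sigma_P$ is smooth and connected, and $\Phi$ maps it
birationally onto a curve $Y_P$ that lies in no hyperplane;
\item[-] the curves $Y_P$ are pairwise distinct.
\end{itemize}
Then
\[
b\ \leq\ \frac{k+1}{N-1}\,H^2 .
\]
\end{theorem}

\begin{proof}
Let $d=H\cdot\Sigma_P$ be the degree of $Y_P$. As $Y_P$ lies in no
hyperplane, $d\geq N$. Choose $t\in\PP^1$ such that $\varpi^{-1}(t)$
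consists of $k$ distinct points $P_1,\dots,P_k$ of $C^\circ$. Then choose
a general hyperplane $\Lambda\subset\PP^N$.

The image of $\Phi$ is a surface, so $\Gamma=\Phi^{-1}(\Lambda)$ is a
smooth irreducible curve by Bertini's theorems. It has degree $d$ over
$C$, and the Riemann-Hurwitz formula gives
\begin{equation}\label{eq:RH}
g(\Gamma)-1\ \geq\ d\,(b-1).
\end{equation}

Let $\gamma:\Gamma\to\PP^1$ be the composite map, which has degree $kd$.
By Lemma~\ref{lemma:position}, the set
$\Lambda\cap(Y_{P_1}\cup\dots\cup Y_{P_k})$ consists of $kd$ points, any
$N$ of which are linearly independent. The map $\Phi$ identifies
$\gamma^{-1}(t)$ with this set. Put
\[
n=\left\lceil\frac{kd-1}{N-1}\right\rceil
\ \leq\ \frac{kd}{N-1}+1\ \leq\ \frac{(k+1)\,d}{N-1}.
\]
By Lemma~\ref{lemma:conditions}, the restriction of sections of
$H^{\otimes n}|_\Gamma$ to $\gamma^{-1}(t)$ is surjective. In other
words, the vector bundle $\gamma_*(H^{\otimes n}|_\Gamma)$, of rank $kd$,
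is generated at $t$ by its global sections. It is therefore a direct sum
of line bundles of nonnegative degree on $\PP^1$, and its Euler
characteristic is at least $kd$.

The degree of $H$ on $\Gamma$ is the self-intersection $H^2$. So the
Riemann-Roch theorem gives
\[
n\,H^2+1-g(\Gamma)\ \geq\ kd .
\]
Combining this with \eqref{eq:RH}, we obtain
$d\,b\leq d\,(b-1+k)\leq n\,H^2$, and the result follows from the bound
on $n$.
\end{proof}

\section{The covering gonality}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that $\cg(\M_g)\geq c\sqrt g$
for all $g\geq2$.
\end{theorem}

\begin{proof}
The covering gonality is at least $1$, so by taking $c\leq1/8$ we can
assume $g\geq56$. We return to the notation of
Sections~\ref{ss:cover} and~\ref{sec:diff}, and we take $M$ and
$q_1,\dots,q_{2g}$ as in Proposition~\ref{prop:siegel}.

Let $\Sigma\to C$ be a smooth projective model of the family of curves
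over $C\setminus D$. After blowing up finitely many points, we can assume
that
\[
\Phi=[q_1:\dots:q_{2g}]:\Sigma\longrightarrow\PP^{2g-1}
\]
is a morphism. Call $H$ its hyperplane class.

We first check the hypotheses of Theorem~\ref{thm:CS}. For all but
finitely many $P$, the fibre $\Sigma_P$ is $X_P$ and $\Phi|_{X_P}$ is
given by $2g$ linearly independent quadratic differentials. So its image
$Y_P$ lies in no hyperplane and has degree at least $2g-1$. On the other
hand,
\[
\deg(X_P\to Y_P)\cdot\deg Y_P\ \leq\ 4g-4 .
\]
Hence $X_P\to Y_P$ is birational. Since $f|_C$ is birational onto its
image, the curves $X_P$ are pairwise non-isomorphic for $P$ in a dense
Zariski open subset of $C$. As $X_P$ is the normalization of $Y_P$, the
corresponding $Y_P$ are pairwise distinct.

Next we bound $H^2$. On the stable family $\pi:S\to C'$, the $q_i$ become
holomorphic sections of
\[
L=\omega_\pi^{2}\otimes\pi^*\rho^*M .
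\]
This line bundle is nef, and its self-intersection is
\[
L^2=r\,\bigl(4\,\kappa\cdot C+8(g-1)\deg M\bigr).
\]
Let $S'$ be a smooth projective surface that maps birationally to $S$ and
resolves the map $S\dashrightarrow\Sigma$, which has degree $r$. Let $L'$
and $H'$ be the pull-backs of $L$ and $H$ to $S'$. Then $L'=H'+F$, where
$F$ is the fixed divisor of the linear system spanned by the $q_i$. Both
$L'$ and $H'$ are nef, so
\[
L^2-r\,H^2=(L'+H')\cdot F\geq0 .
\]
Thus $H^2\leq4\,\kappa\cdot C+8(g-1)\deg M$.

Now Theorem~\ref{thm:CS} with $N=2g-1$ and Proposition~\ref{prop:siegel}
give
\begin{equation}\label{eq:final}
(2g-2)\,b\ \leq\ (k+1)\left(4\,\kappa\cdot C+8\,\frac{g-1}{g-3}\,k\,\ell\right).
\end{equation}
By Lemma~\ref{lemma:area} and Proposition~\ref{prop:colength}, the right
hand side is at most $2k\,(192+9c_0k)\,b$. Since $b>0$, we conclude that
\[
g-1\ \leq\ (192+9c_0)\,k^2 . \qedhere
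\]
\end{proof}

\subsection{Families containing the general curve}
Recall that, if a curve dominates another one, then its gonality is at
least as large. We keep the constant $c\leq1/8$ of
Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:main}
Let $g\geq3$.
\begin{itemize}
\item[(a)] If a non-isotrivial algebraic family of curves over an
irreducible curve has a very general curve of genus $g$ among its
fibres, then the base has gonality at least $c\sqrt g$.
\item[(b)] If an irreducible variety $W$ has a dominant rational map to
$\M_g$, then $\irr(W)\geq c\sqrt g$.
\item[(c)] For every $n\geq1$, we have
$c\sqrt g\leq\cg(\M_{g,n})\leq\lfloor(g+3)/2\rfloor$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The curves in $\Mbar_g$ of gonality less than $c\sqrt g$ form
countably many algebraic families. By Theorem~\ref{thm:main}, each of
these families is contained in a proper closed subset of $\Mbar_g$.

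(b) Let $W\dashrightarrow\PP^n$ be a dominant map of degree $\irr(W)$ and
let $x\in W$ be a general point. This map is \'etale at $x$, and the map
to $\M_g$ has nonzero differential there. Take a general line through
the image of $x$. The component of its preimage that contains $x$ has
gonality at most $\irr(W)$ and is not contracted in $\M_g$. Hence
$\cg(\M_g)\leq\irr(W)$.

(c) A covering family of curves in $\M_{g,n}$ either projects to a
covering family of curves in $\M_g$, or its general member lies in a
fibre of $\M_{g,n}\to\M_g$. In the first case Theorem~\ref{thm:main}
applies. In the second case, the member dominates a general curve $X$ of
genus $g$, whose gonality is $\lfloor(g+3)/2\rfloor$
\cite[Chapter V]{ACGH}. The upper bound is obtained by moving one marked
point along $X$.
\end{proof}

Part (b) applies, for instance, to the moduli spaces of spin and Prym
curves, to the universal Jacobian, and to the Hurwitz spaces and Severi
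varieties that dominate $\M_g$.

\subsection{The constant and the exponent}

\begin{remark}
The constant $c$ is effective but small, because of $e_0$. Bakker and
Grushevsky \cite{BG} have recently shown that the least slope of an
effective divisor on $\Mbar_g$ tends to $0$. Their result gives
$\delta\cdot C=o(b)$ as $g\to\infty$, and so $\ell\leq(76+o(1))\,b$. Then
\eqref{eq:final} yields
\[
\liminf_{g\to\infty}\frac{\cg(\M_g)}{\sqrt g}\ \geq\ \frac1{\sqrt{304}}\ >\ \frac1{18}.
\]
Theorem~\ref{thm:main} itself does not depend on \cite{BG}.
\end{remark}

\begin{remark}
We do not claim that the exponent $1/2$ is optimal. The known upper
bound for $\cg(\M_g)$ is a Hurwitz number, which grows faster than
exponentially \cite[\S1]{ABL}. In \eqref{eq:final}, one factor of $k$
comes from Siegel's lemma. The other one is the degree of the forms used
to separate the curves $Y_{P_1},\dots,Y_{P_k}$, and any improvement of
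that step would improve the exponent.
\end{remark}

\appendix
\section{Two facts from projective geometry}\label{app}

The first lemma is the general position theorem of
\cite[Chapter III]{ACGH}. It is usually stated for an irreducible curve,
so we include a proof for the reducible case.

\begin{lemma}\label{lemma:position}
Let $Y\subset\PP^N$, with $N\geq3$, be a reduced curve none of whose
components lies in a hyperplane. A general hyperplane meets $Y$ in
$\deg Y$ distinct points, any $N$ of which are linearly independent.
\end{lemma}

\begin{proof}
The hyperplanes that meet $Y$ transversally at smooth points form a dense
Zariski open set, inside which the conclusion is a Zariski open
condition. Suppose that it always fails. On a small ball of such
hyperplanes, the intersection points vary holomorphically, so a fixed set
of at most $N$ of them is dependent throughout the ball. Choose a minimal
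such set $x_0,\dots,x_j$. Then $2\leq j\leq N-1$.

Write $x_i=[v_i(t_i)]$, where $v_i$ is a local parametrization of $Y$
with values in $\C^{N+1}$ and $t_i$ is a function of the hyperplane.
After passing to a smaller ball, $v_1,\dots,v_j$ are independent and
\[
v_0=\sum_{i=1}^j\mu_iv_i ,
\]
where the functions $\mu_i$ do not vanish. If $\alpha$ is an equation of
the hyperplane, differentiating $\alpha(v_i(t_i))=0$ gives
$\alpha(v_i')\,dt_i=-(d\alpha)(v_i)$, and $\alpha(v_i')\neq0$ by
transversality. So $dt_1,\dots,dt_j$ are independent. Differentiating
the expression of $v_0$, we get
\[
v_0'\,dt_0\equiv\sum_{i=1}^j\mu_i\,v_i'\,dt_i
\pmod{v_1,\dots,v_j}.
\]
Hence $v_1'$ and $v_2'$ lie in the span of $v_0',v_1,\dots,v_j$. It
follows that the $j+2$ vectors
\[
v_1,\ v_1',\ v_2,\ v_2',\ v_3,\ \dots,\ v_j
\]
are dependent for all $(t_1,\dots,t_j)$ in an open subset of $\C^j$.

Now, no branch of $Y$ lies in a hyperplane. So, given a proper subspace
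$W\subset\C^{N+1}$, we have $v_i\notin W$ for general $t_i$. If $W$ has
codimension at least $2$, then $v_i$ and $v_i'$ are even independent
modulo $W$ for general $t_i$, because otherwise the image of $v_i$ in
$\PP(\C^{N+1}/W)$ would be constant. As $j+2\leq N+1$, we can choose
$t_1,\dots,t_j$ one after the other in such a way that the $j+2$ vectors
above are independent. This is a contradiction.
\end{proof}

The second lemma is due to Castelnuovo.

\begin{lemma}\label{lemma:conditions}
Consider at least $N$ and at most $n(N-1)+1$ points of $\PP^{N-1}$, any
$N$ of which are linearly independent. They impose independent
conditions on forms of degree $n$.
\end{lemma}

\begin{proof}
Given one of the points $x$, divide the others into $n$ groups of at most
$N-1$ points. Each group lies in a hyperplane that misses $x$. The
product of the equations of these hyperplanes vanishes at all the points
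except $x$.
\end{proof}

\begin{thebibliography}{BDELU17}

\bibitem[ABL20]{ABL}
D.~Agostini, I.~Barros and K.-W.~Lai,
\emph{On the irrationality of moduli spaces of K3 surfaces},
arXiv:2011.11025.

\bibitem[ACG11]{ACG}
E.~Arbarello, M.~Cornalba and P.~Griffiths,
\emph{Geometry of algebraic curves, Vol.~II}, Springer, 2011.

\bibitem[ACGH85]{ACGH}
E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris,
\emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem[BDELU17]{BDELU}
F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery,
\emph{Measures of irrationality for hypersurfaces of large degree},
Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[BG26]{BG}
B.~Bakker and S.~Grushevsky,
\emph{The asymptotic slopes of $\overline M_g$ and $\overline A_g$},
arXiv:2612.02343.

\bibitem[EH87]{EH}
D.~Eisenbud and J.~Harris,
\emph{The Kodaira dimension of the moduli space of curves of genus
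$\geq23$}, Invent. Math. \textbf{90} (1987), 359--387.

\bibitem[Far26]{Far}
G.~Farkas,
\emph{The covering genus of the moduli space of curves},
arXiv:2612.11623.

\bibitem[HM82]{HM}
J.~Harris and D.~Mumford,
\emph{On the Kodaira dimension of the moduli space of curves},
Invent. Math. \textbf{67} (1982), 23--88.

\bibitem[Kon92]{Kon}
M.~Kontsevich,
\emph{Intersection theory on the moduli space of curves and the matrix
Airy function}, Comm. Math. Phys. \textbf{147} (1992), 1--23.

\bibitem[Mir07]{Mir}
M.~Mirzakhani,
\emph{Weil-Petersson volumes and intersection theory on the moduli space
of curves}, J. Amer. Math. Soc. \textbf{20} (2007), 1--23.

\bibitem[Mon09]{Mon}
G.~Mondello,
\emph{Triangulated Riemann surfaces with boundary and the Weil-Petersson
Poisson structure}, J. Differential Geom. \textbf{81} (2009), 391--436.

\bibitem[Wol83]{Wol}
S.~Wolpert,
\emph{On the homology of the moduli space of stable curves},
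Ann. of Math. (2) \textbf{118} (1983), 491--523.

\end{thebibliography}

\end{document}
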